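\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf R}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sN}{{\mathsf N}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\jun}{jun}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\setlength\parskip{4pt}
\title[Absence of junctions in min-max varifolds]{Absence of junctions in min-max varifolds of dimension two, three and four}
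\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A junction is a stationary union of half-planes with a common boundary which is not a sum of planes. We prove that an Almgren--Pitts min-max varifold of dimension $m\in\{2,3,4\}$ has no junction as a tangent cone, in any codimension and for any Riemannian metric. Its density is therefore an integer outside a set of dimension at most $m-3$, and when $m=2$ all of its tangent cones are sums of planes.

This follows from a compactness theorem for stable integral varifolds of these dimensions, with arbitrary codimension and multiplicity. If the junction points of such a varifold have zero $(m-1)$-dimensional measure, then there are none, and none appear in limits.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In a closed Riemannian manifold $N$, the min-max method of Almgren and Pitts (\cite{A1}, \cite{P}) produces a nonzero stationary integral varifold of each dimension $1\le m<\dim N$. This paper concerns the singularities of these varifolds in arbitrary codimension, and specifically the following question:

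\textit{Can a min-max varifold contain sheets which meet along a common edge and do not continue through it?}

To make this precise, call a stationary integral $m$-varifold a \emph{classical cone} if it is a finite sum of half-planes bounded by one $(m-1)$-dimensional subspace, its \emph{axis}. Call it a \emph{junction} if it is not a sum of $m$-planes. Let $\jun V$ be the set of points at which some tangent cone of $V$ is a junction. Our answer (Theorem~\ref{minmax}) is as follows.

\noindent{\sc Min-Max Theorem}. \emph{Let $m\in\{2,3,4\}$, and let $V$ be an $m$-dimensional Almgren--Pitts varifold in a closed Riemannian manifold, obtained with coefficients in ${\mathbf Z}$ or ${\mathbf Z}_2$. Then $\jun V=\emptyset$. At each point of the support outside a set of Hausdorff dimension at most $m-3$, some tangent cone is a sum of planes. If $m=2$, every tangent cone is a sum of planes.}

A min-max varifold is locally modelled on limits of stable varifolds, which may themselves be singular. Here stability refers to deformations of the ambient space. Most of the paper is devoted to the following result about such limits (Theorem~\ref{compact}).

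\noindent{\sc Compactness Theorem}. \emph{Let $m\in\{2,3,4\}$. If stable integral $m$-varifolds $V_k$ with $\cH^{m-1}(\jun V_k)=0$ converge to $V$, then $\jun V=\emptyset$.}

Applied to a constant sequence, this gives:

\noindent{\sc Corollary}. \emph{If $V$ is a stable integral varifold of dimension $m\in\{2,3,4\}$, then $\jun V$ has positive $\cH^{m-1}$-measure in every open set which it meets.}

Neither hypothesis of the Compactness Theorem can be dropped. Three half-planes meeting at equal angles form a stable varifold. Karcher's saddle towers (\cite{K}) are smooth and unstable, and their rescalings converge to classical cones which in general are junctions.

In codimension one, min-max varifolds are smooth outside a set of codimension seven, by the work of Pitts \cite{P} and Schoen--Simon \cite{SS}. Wickramasekera's Minimum Distance Theorem \cite{W} excludes non-planar classical cones from limits of stable codimension one varifolds without classical singularities. Corresponding results for immersed hypersurfaces are in \cite{MX} and \cite{WZ}. These theories rest on the scalar stability inequality for hypersurfaces.

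In higher codimension, Cheng and Zhou \cite{CZ} identify the lack of an analogue of the Schoen--Simon estimates, even for surfaces, as a major obstacle to the regularity of min-max varifolds; see also \cite{KMW}. Recent preprints (\cite{O1}, \cite{O2}) show that the singular set of a stationary integral varifold in Euclidean space has dimension at most $m-1$, a bound which junctions attain. For $m=1$ the method of Pitts yields geodesic nets, and Chodosh and Mantoulidis \cite{CM} use a different construction to avoid junctions when $N$ is a surface.

We do not prove full regularity. Our theorems allow sheets to cross, and they do not estimate the set of branch points. They also leave the case $m\ge5$ open. The restriction on $m$ comes from the sign of the factor $m-4$ in (\ref{Ebar}).

\noindent{\bf Outline of the method.} Suppose that some junction occurs as a limit, and choose one, $\bC$, of least density. Such an induction on density is used in \cite{W}. The half-planes of $\bC$ may have multiplicity, and a nearby stable varifold $V$ may branch over them, so we cannot write $V$ as a union of graphs. We work instead with the excess
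$$\cE=\int\big(a+|x^\perp|^2\big)\,dV,$$
where $a$ is the squared length of the normal part of the axis, and $x$ is the position vector measured from the axis. Both terms appear in Simon's estimates \cite{S2} for cylindrical cones. We show that $\cE$ decays on average along the axis. Iteration then produces a set of junction points of $V$ of positive measure.

There are three steps. First, the choice of $\bC$ forces a cylindrical limit near $\bC$ to be a cone. This allows us to follow the axis to small scales, and to control $x^\perp$ by $a$ along the way (Sections~\ref{least}--\ref{tree}). Second, we blow up by the excess (Section~\ref{blowups}). The average of the sheets over each half-plane is harmonic and smooth up to the axis. Their deviation from the average is controlled by a lower bound for projected mass.

The third step is to show that $a$ does not concentrate on the axis, as it does for a saddle tower. Stability enters here. We test it with a longitudinal wave along the axis, coupled to a dilation of the cross-sections (Section~\ref{stab}). When $m=4$ this controls only $\int a^2$. We recover $\int a$ by applying the second step at all intermediate scales (Section~\ref{nonconc}).

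\section{Notation}

We fix $m\in\{2,3,4\}$ and $n>m$, and put $d=n-m+1$. A point of $\R^n$ is written $X=(x,y)\in\R^d\times\R^{m-1}$. The standard basis of $L_0=\{0\}\times\R^{m-1}$ is $e_1,\dots,e_{m-1}$.

$K_r=\{|x|<r,\ |y|_\infty<r\}$ and $K_r(Z)=Z+K_r$. For a cube $D$, the concentric cube with $\lambda$ times the side is $\lambda D$. Lebesgue measure is denoted by $\cL$ or $|\cdot|$.

For a varifold $V$ (see \cite{All}, \cite{S1}), $\|V\|$ is its weight and $V_{Z,r}$ is its image under $X\mapsto(X-Z)/r$. In an integral $\int f\,dV$ over pairs $(X,S)$, we let $\pi$ and $\pi^\perp$ be the orthogonal projections onto $S$ and $S^\perp$, and write $v^\perp=\pi^\perp v$.

For an $(m-1)$-dimensional subspace $L$, let $x_L$ be the projection of $X$ onto $L^\perp$. Let $a_L=\sum|v_p^\perp|^2$, where $\{v_p\}$ is an orthonormal basis of $L$. We write $a=a_{L_0}$.

For an $n\times n$ matrix $A$, the second variation integrand is
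$$\sB_S(A)=|\pi^\perp A\pi|^2+(\tr\pi A)^2-\tr(\pi A\pi A).$$

We write $f\lesssim g$ for $f\le Cg$. Constants may depend on $n$, on the cone $\bC$ of Section~\ref{least}, and on fixed domains, cutoff functions and mass bounds.

\section{Statement of the main theorems}\label{main}

\noindent{\bf The class $\cS(U,\mu)$.} For $U\subset\R^n$ open and $\mu>0$, this consists of the integral $m$-varifolds $V$ in $U$ with the following properties, where $\Psi\in C^1_c(U;\R^n)$ is arbitrary.
\begin{itemize}
\item[($\cS1$)] $\big|\int\dv_S\Psi\,dV\big|\le\mu\int|\Psi|\,dV$.
\item[($\cS2$)] $\int\sB_S(D\Psi)\,dV\ge-\mu\int\big(|\Psi||D\Psi|+\mu|\Psi|^2\big)\,dV$.
\item[($\cS3$)] $\cH^{m-1}(\jun V)=0$.
\end{itemize}

\noindent{\bf Remarks.} {\bf(1)} A stationary, stable varifold in a closed submanifold $N\subset\R^n$ satisfies ($\cS1$) and ($\cS2$) with $\mu=\mu(N)$; see Lemma~\ref{riem}.

\noindent{\bf(2)} We regard $\mu$ as attached to $V$, and attach $\mu r$ to $V_{Z,r}$. Conditions ($\cS1$) and ($\cS2$) pass to varifold limits. By ($\cS1$), the monotonicity formula and Allard's compactness theorem are available, and convergence of varifolds implies local Hausdorff convergence of supports.

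\begin{theorem}[{\sc Compactness Theorem}]\label{compact}
If $V_k\in\cS(U,\mu)$ have locally uniformly bounded mass, then a subsequence converges to some $V\in\cS(U,\mu)$ with $\jun V=\emptyset$.
\end{theorem}

Let $\cZ$ be the class of varifolds, defined in open subsets of $\R^n$, which on each relatively compact open subset $U$ are limits of $V_k\in\cS(U,\mu_k)$ with $\mu_k\to0$. It is closed under rigid motions, dilations and limits, and so under taking tangent cones.

\begin{theorem}[{\sc Minimum Distance Theorem}]\label{mindist}
No junction belongs to $\cZ$.
\end{theorem}

Theorem~\ref{compact} follows at once, because the tangent cones of the limit $V$ belong to $\cZ$. The term ``almost minimizing'' in the next theorem is recalled in Section~\ref{mm}.

\begin{theorem}[{\sc Min-Max Theorem}]\label{minmax}
Let $V$ be a stationary integral $m$-varifold in a closed Riemannian manifold, almost minimizing in small annuli over ${\mathbf Z}$ or ${\mathbf Z}_2$. Then $\jun V=\emptyset$, and every tangent cone of $V$ which is invariant along an $(m-2)$-dimensional subspace is a sum of $m$-planes. Such a tangent cone exists at each point of $\spt\|V\|$ outside a set of dimension at most $m-3$, which is empty if $m=2$.
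\end{theorem}

Theorems~\ref{mindist} and~\ref{minmax} are proved in Sections~\ref{MD} and~\ref{mm} respectively.

\section{A junction of least density}\label{least}

From here to the end of Section~\ref{MD} we suppose that $\cZ$ contains a junction. We fix one with axis $L_0$,
$$\bC=\sum_iq_i\,\big|\{tw_i:t>0\}\times\R^{m-1}\big|,$$
for which $q=\sum q_i$ is least. The $w_i\in\R^d$ are distinct unit vectors, and $\sum q_iw_i=0$. Since $\bC$ is a junction, the measure $\omega_\bC=\sum q_i\delta_{w_i}$ is not even. Since $\bC$ is not a plane, $q_i<q/2$ for each $i$, and the map
\begin{equation}\label{nondeg}
c\mapsto\sum_iq_ic^{\perp_i}\quad\mbox{is positive definite on }\R^d,\qquad c^{\perp_i}=c-(c\cdot w_i)w_i .
\end{equation}

We say that $V$ is \emph{$\delta$-close in $K_R$} if $V\in\cS(K_R,\mu)$ with $\mu\le\delta$, and
\begin{equation}\label{close}
\Big|\int f\,d\|V\|-\int f\,d\|\bC\|\Big|\le\delta\quad\mbox{for all 1-Lipschitz $f$ supported in }K_R.
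\end{equation}
Such varifolds converge to $\bC$ as $\delta\to0$. In statements about them, $o(1)$ is a quantity which tends to zero with $\delta$.

A stationary integral varifold with $a=0$ in a product domain has the form $W_0\times\R^{m-1}$. By \cite{AA}, $W_0$ is a locally finite network of segments.

\begin{lemma}\label{cyl}
Let $W=W_0\times\R^{m-1}$ belong to $\cZ$ in a product domain.
\begin{itemize}
\item[(a)] If the density of $W$ is everywhere less than $q/2$, then $W_0$ is a sum of straight segments with no endpoints in its domain.
\item[(b)] If $W$ satisfies (\ref{close}) in $K_{24}$ with $\delta$ small, then in $K_{20}$ it is a translated classical cone with axis $\{z\}\times\R^{m-1}$, and $|z|=o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a), the choice of $q$ shows that the tangent cone at each vertex of $W_0$ is a sum of lines. So every edge continues straight through.

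In case (b), densities in $\{1<|x|<23\}$ are at most $\max q_i+o(1)<q/2$. By (a), $W_0$ consists in $\{2<|x|<22\}$ of $q$ segments, of which $q_i$ have direction $w_i+o(1)$. If all densities in $\{|x|<23\}$ were below $q/2$, these directions would occur in opposite pairs. This is impossible for small $\delta$, since $\omega_\bC$ is not even. Hence $W_0$ has density at least $q/2$ at some point $z$, and necessarily $|z|=o(1)$. The first variation formula for $x-z$ gives $\|W_0\|(B_{21}(z))\le21q$. Equality therefore holds in the monotonicity formula, and $W_0$ is a cone about $z$.
\end{proof}

\section{First variation in cylindrical coordinates}\label{first}

Put $s=|x|$, $e_0=w=x/s$, and $\Pi(X)=(s,y)\in\R^m$. Indices $\alpha,\alpha'$ run from $0$ to $m-1$, and $p$ runs from $1$ to $m-1$. Define
$$g_{\alpha\alpha'}=e_\alpha^\perp\cdot e_{\alpha'}^\perp,\qquad b=g_{00}=|x^\perp|^2/s^2.$$
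Then $0\le g\le I$ and $\tr g=a+b$. The Jacobian of $\Pi|_S$ is $J=\sqrt{\det(I-g)}$, so
\begin{equation}\label{jac}
1-\tr g\le J\le e^{-\tr g/2},\qquad 1-J=\tfrac12\tr g+O\big((\tr g)^2\big).
\end{equation}
A vector field $\xi$ on $\{s>0\}\subset\R^m$ has the lift $\hat\xi=\sum\xi^\alpha(\Pi)e_\alpha$. Since $\dv_Sx=1+a$, we have $\dv_Sw=(a+b)/s$, and hence
\begin{equation}\label{div}
\dv_S\hat\xi=\dv\xi-D\xi:g+s^{-1}\xi^0\tr g .
\end{equation}
Functions of $(s,y)$ will be regarded as functions of $X$ without comment.

Let $\Omega\Subset\{s>0\}$ be an open box, let $\varphi\in C^1_c(\Omega)$, and let $f$ be a function on the unit sphere with $|f|,|\nabla f|\le1$. Testing ($\cS1$) with $f(w)\varphi e_\alpha$ gives
\begin{equation}\label{ang}
\int f(w)\,\partial_\alpha\varphi\,dV=\int\frac\varphi s\,\nabla f(w)\cdot e_\alpha^\perp\,dV+O\Big(\int_{\Pi^{-1}\Omega}\tr g\,dV+\mu\Big).
\end{equation}
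If $\varphi,\varphi'\in C_c^\infty(\Omega)$ have equal integrals, then $\varphi-\varphi'$ is the divergence of a compactly supported field. For $\mu\le1$ it follows that
\begin{equation}\label{drift}
\Big|\int f(w)(\varphi-\varphi')\,dV\Big|\lesssim\Big(\int_{\Pi^{-1}\Omega}\tr g\,dV+\mu\Big)^{1/2}.
\end{equation}

Now let $V$ be $\delta$-close in a box containing $\Pi^{-1}\overline\Omega$, with $\delta$ small. Over $\Omega$, $V$ splits into pieces $V^i$, one near each half-plane of $\bC$. We call them \emph{wings}. For one wing define measures on $\Omega$ by
$$M=\Pi_\#\|V^i\|-q_i\cL,\qquad T=\Pi_\#(g\|V^i\|),\qquad\sigma=|M|+\tr T.$$
By the area formula, $\Pi_\#(J\|V^i\|)=\sN\cL$ for an integer-valued function $\sN\ge0$. By (\ref{jac}) and (\ref{div}),
\begin{gather}
0\le M-(\sN-q_i)\cL\le\tr T,\label{count}\\
\int\dv\xi\,dM-\int D\xi:dT+\int\frac{\xi^0}s\,d\tr T=O\Big(\mu\int|\xi|\,dV^i\Big)\label{F}
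\end{gather}
for $\xi\in C^1_c(\Omega;\R^m)$.

The first lemma is a quantitative constancy theorem. The same argument is used for nearest point projections in \cite[Section 2]{O1}.

\begin{lemma}\label{const}
There is $\eta_0>0$ such that if $D$ is a cube with $2D\subset\Omega$, if $\mu\le\eta_0$, and if $|M(D)|+|M(2D)|+\tr T(2D)\le\eta_0|D|$, then
$$\sigma(D)+|\{\sN\ne q_i\}\cap D|\lesssim\tr T(2D)+\mu|D|.$$
\end{lemma}

\begin{proof}
Rescale so that $|D|=1$, and call the right side $E$. By (\ref{F}), $\nabla M=\dv T+F$ in $2D$, with $|F|(2D)\lesssim E$. Restrict $T$ and $F$ to $2D$ and put $P=\Delta^{-1}(\dv\dv T+\dv F)$. Then $M-P$ is harmonic in $2D$, and its gradient is $O(E)$ as a distribution. So $M-P=c+O(E)$ on $\frac32D$ for a constant $c$. In particular
$$\int\varphi\,dM=c\int\varphi+O(E)$$
for each fixed smooth $\varphi$ supported in $\frac32D$. Approximating $1_D$ from above and below shows that $|c|\le1/4$ if $\eta_0$ is small.

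Apply the Calder\'on--Zygmund weak type inequality to mollifications of $P$, and use (\ref{count}). This gives $|\{|\sN-q_i-c|>t\}\cap\frac32D|\lesssim E/t$. Since $\sN$ is an integer, the choice $t=CE$ yields $|c|\lesssim E$, and the choice $t=1/2$ bounds the measure of $\{\sN\ne q_i\}$. By (\ref{count}), the negative part of $M$ has mass $O(E)$ in $\frac32D$. The displayed identity then bounds the positive part in $D$.
\end{proof}

The next lemma supplies test fields for (\ref{F}) adapted to the small set $\{\sN<q_i\}$. Serre \cite{Se} tests divergence-free tensors with Monge--Amp\`ere potentials, and the convex envelope argument is due to Alvarez, Lasry and Lions \cite{ALL}. The lower bound for $M$ that we derive from it in Section~\ref{blowups} is related to the results on concentration in \cite{GR}, which we do not need.

\begin{lemma}\label{pot}
If $\phi\in C_c^\infty(\R^m)$ and $0\le\phi\le1$, then there is a convex function $\Phi$ on $\R^m$ with $\phi\le\Delta\Phi\le1$ and ${\rm Lip}\,\Phi\lesssim\|\phi\|_{L^m}$.
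\end{lemma}

\begin{proof}
We may assume $\phi\ne0$. Choose $\lambda$ with $|B_\lambda|=\int\phi^m$. By the theorems of Brenier and McCann (\cite[Theorems 2.12 and 4.8]{V}), there is a convex $\lambda$-Lipschitz function $u$ with $\det D^2u=\phi^m$ almost everywhere on $\{\phi>0\}$. Hence $\Delta u\ge\phi$.

Let ${\mathcal F}$ be the family of continuous functions $f\ge u$ with $\Delta f\le1$. The latter means that the average of $f$ over each sphere $\partial B_r(z)$ is at most $f(z)+r^2/2m$. The family contains $f_0=u(0)+\lambda(m^2\lambda^2+|z|^2)^{1/2}$ and is closed under minima. It is also closed under passing to the convex envelope $f_*$. Indeed, if $z=\sum t_lz_l$ is a convex combination, then $f_*(z+z')\le\sum t_lf(z_l+z')$, and we may average over $|z'|=r$.

Thus $\Phi=\inf{\mathcal F}$ is the infimum of a downward directed family of convex functions. It is convex and belongs to ${\mathcal F}$. It is $\lambda$-Lipschitz because $\Phi\le f_0$. In any ball, let $H$ solve $\Delta H=\phi$ with boundary values $\Phi$. Then $H\ge u$, so replacing $\Phi$ by $\min(\Phi,H)$ in that ball gives a member of ${\mathcal F}$. Hence $\Phi\le H$. As the ball is arbitrary, $\Delta\Phi\ge\phi$.
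\end{proof}

\section{Estimates away from the axis}\label{away}

A plane parallel to $L_0$ which misses $L_0$ has $b$ proportional to $s^{-2}$. We show that a wing obeys the same law, with errors controlled by $a$. Put
$$\Omega_t=\big(\tfrac18-\tfrac t{32},\,8+t\big)\times(-8-t,\,8+t)^{m-1},\qquad0\le t\le2.$$
In this section $V$ is $\delta$-close in $K_{16}$ and $\Omega=\Omega_2$.

\begin{lemma}\label{whit}
For each $\eps>0$ there are $\delta,\eta_1,C_\eps>0$ with the following property. Let $D$ be a cube of side $\rho$, with $2D\subset\Omega$ and $\sigma(2D)\le\eta_1|D|$. If $\varphi\in C_c^1(D)$ and $|\varphi|+\rho|\nabla\varphi|\le1$, then
$$\Big|\int\varphi\,d\big(M-\tfrac12\tr T\big)\Big|\le\eps\,\sigma(2D)+C_\eps\sum_pT_{pp}(2D).$$
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. Let $O$ be the open set where the maximal function of $\sigma|_{2D}$ exceeds $\eta$, so that $|O|\lesssim\sigma(2D)/\eta$. Off $O$ we have $\sigma\le\eta\cL$. Hence $\sN=q_i$ there, and by the area formula $\tr g\le\eta$ almost everywhere over this set. By (\ref{jac}), its contribution to the integral is $O(\eta\,\sigma(2D))$.

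Take a Whitney decomposition of $O$ into cubes $B$ for which the cubes $4B$ lie in $O$, have bounded overlap, and satisfy $\sigma(4B\cap2D)\lesssim\eta|B|$. Let $\varphi_B\in C_c^1(2B)$ be an associated partition of unity. If $\eta_1\ll\eta$, then $4B\subset2D$ whenever $\varphi\varphi_B\ne0$. We claim that if $\delta,\eta_1,\tau$ are small in terms of $\eta$, and $\sum_pT_{pp}(4B)\le\tau|B|$, then
\begin{equation}\label{wclaim}
\Big|\int\varphi\varphi_B\,d\big(M-\tfrac12\tr T\big)\Big|\le C\eta^2|B|,
\end{equation}
with $C$ independent of $\eta$. The other cubes have total volume $O(\tau^{-1}\sum_pT_{pp}(2D))$, and each contributes $O(\eta|B|)$. So the claim proves the lemma.

Consider a sequence of such cubes with $\delta,\eta_1,\tau\to0$. Their sides tend to zero. Rescale each to unit size. The wing has bounded mass over $4B$, so by monotonicity its support over $3B$ is covered by a bounded number of unit balls. Along a subsequence these form clusters of bounded diameter whose mutual distances tend to infinity. After translation, each cluster converges to some $W\in\cZ$ in the slab $\{(x\cdot w_i,y)\in3B\}$, and $\Pi$ converges to the linear projection which defines this slab.

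The varifold $W$ has bounded support, has $a=0$, and has density at most $q_i<q/2$. By Lemma~\ref{cyl}(a), its cross-section is a sum of segments crossing the slab. Let $\theta_l$ be the angles between $w_i$ and the segments of all the clusters. The limits of $M$ and $\tr T$ have the constant densities $\sum\sec\theta_l-q_i$ and $\sum\sin^2\theta_l\sec\theta_l$, and both are $O(\eta)$. Therefore $\theta_l^2\lesssim\eta$, there are exactly $q_i$ segments, and the limit of $M-\frac12\tr T$ has density $O(\eta^2)$. This proves (\ref{wclaim}).
\end{proof}

Fix a smooth function $\varphi_0=\psi_0(s)\chi_0(|y|)\ge0$ of integral one, supported in $\{1<s<2,\ |y|<1\}$. Put $\beta(V)=\int\varphi_0\,b\,dV$.

\begin{proposition}\label{wing}
Let $\delta$ be small, and put $A=\int_{\Pi^{-1}\Omega_2}a\,dV+\mu$. Let $\varphi_1(s,y)=2^m\varphi_0(2s,2(y-y_1))$, where $|y_1|_\infty\le1$. Then
$$\int_{\Pi^{-1}\Omega_0}b\,dV\lesssim\beta(V)+A,\qquad\beta(V)\le\tfrac13\int\varphi_1\,b\,dV+CA.$$
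\end{proposition}

\begin{proof}
It suffices to treat one wing. Put $f(t)=\sigma(\Omega_t)$ and $\beta=\int\varphi_0\,dT_{00}$. Fix $\eps>0$. Suppose that $t+\rho\le1$ and $f(t+\rho)\le\eta_2\rho^m$. Here $\eta_2=\eta_2(\eps)$ is so small that Lemmas~\ref{const} and~\ref{whit} apply to all cubes of side $\rho/1000$ which meet $\Omega_{t+\rho/2}$. Write $\approx$ for equality up to
$$C\eps f(t+\rho)+C_\eps\rho^{-2}A.$$
If $\varphi$ is supported in $\Omega_{t+\rho/2}$ and $|\varphi|+\rho|\nabla\varphi|\lesssim1$, then Lemma~\ref{whit} gives
\begin{equation}\label{half}
\int\varphi\,dT_{00}\approx2\int\varphi\,dM.
\end{equation}

Note that $|T_{0p}|(\Omega_{t+\rho})\le(Af(t+\rho))^{1/2}$. Apply (\ref{F}) to $\xi=(0,\psi(s)\zeta(y))$ and to $\xi=(\Xi(s)\chi(y),0)$, using (\ref{half}) in the second case. We obtain
$$\int\psi\dv\zeta\,dM\approx0,\qquad\int(2\Xi/s-\Xi')\chi\,dM\approx0,$$
provided these fields are supported in $\Omega_{t+\rho/2}$ and $\psi,\zeta,\Xi',\chi$ are bounded with derivatives $O(1/\rho)$. A function of $y$ with integral zero has the form $\dv\zeta$. A function $\psi$ with $\int\psi s^{-2}ds=0$ equals $2\Xi/s-\Xi'$ for $\Xi(s)=-s^2\int_0^s\psi(r)r^{-2}dr$. Hence for products $\varphi=\psi(s)\chi(y)$,
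\begin{equation}\label{law}
\int\varphi\,dT_{00}\approx\frac{\int\varphi s^{-2}}{\int\varphi_0s^{-2}}\ \beta .
\end{equation}
Take $\varphi\ge0$ equal to one on $\Omega_{t+\rho/4}$, use Lemma~\ref{const}, and fix $\eps$ small. With $\theta=2^{-m-1}$ and $B=C(\beta+A)$, we find that
$$f(t)\le\theta f(t+\rho)+B\rho^{-2}\quad\mbox{whenever }f(t+\rho)\le\eta_2\rho^m.$$

We have $B=o(1)$, and $f(1)=o(1)$ by Lemma~\ref{const}. Let $k$ be the largest integer with $2^{(m+2)k}B\le c\eta_2$, where $c$ is a small constant. Descend from $t=1$ in $2k$ steps of lengths $2^{-3},\dots,2^{-k-2},2^{-k-2},\dots,2^{-3}$. By induction, after $l$ steps of which the last has length $\rho$, the value of $f$ is at most $\theta^lf(1)+2B\rho^{-2}$. This bound also shows that the next step is permitted. The total length is less than $1/2$, and $\theta^{2k}\lesssim B$. Hence $f(1/2)\lesssim\beta+A$, which gives the first assertion.

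For the second, apply (\ref{law}) to $\varphi_1$ with $t=0$, $\rho=1/2$ and a smaller $\eps$. The ratio of integrals equals $4$, and the error is at most $\beta+CA$.
\end{proof}

\section{Following the axis to small scales}\label{tree}

For $V\in\cS(K_{24},\mu)$ and an $(m-1)$-dimensional subspace $L$, define the excess
$$\cE(V,L)=\int_{K_{24}}\big(a_L+|x_L^\perp|^2\big)\,dV+\mu^{1/2}.$$
Define a measure $\omega(V,L)$ on the unit sphere of $\R^n$ by
$$\int f\,d\omega(V,L)=\int f\big(x_L/|x_L|\big)\,\psi_0(|x_L|)\,\chi_0(|X-x_L|)\,dV.$$
Such measures are given the norm dual to $\max(\sup|f|,\sup|\nabla f|)$. We have $\omega(\bC,L_0)=\omega_\bC$, and a classical cone with axis $L$ is determined by this measure.

In this section $V_k\in\cS(K_{24},\mu_k)$ converge to $\bC$, and $\cE=\cE(V_k,L_0)\to0$. We usually omit the index $k$.

Fix $\delta_*>0$ so small that Proposition~\ref{wing} applies to $V_{(c,0),1}$ whenever $V$ is $\delta_*$-close in $K_{32}$ and $|c|\le\delta_*$. Call $V$ \emph{centered} if $\beta(V)\le\beta(V_{(c,0),1})$ for $|c|\le\delta_*/2$. By (\ref{nondeg}), $\beta(\bC_{(c,0),1})$ vanishes only for $c=0$. Minimizing over $|c|\le\delta_*$, we see that a $\delta$-close varifold becomes centered after a translation of size $o(1)$.

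\noindent{\bf Selected cubes.} Let $Y=[-2,2)^{m-1}$. A dyadic cube $Q\subset Y$ of side $\ell=\ell_j=2^{-j}$ has \emph{generation} $j$, and its center is $y_Q$. We shall select certain cubes, each with a point $Z_Q=(c_Q,y_Q)$ such that $V_Q=V_{Z_Q,\ell}$ is centered. For a selected cube put
$$\beta_Q=\beta(V_Q),\qquad t_Q=\int_{K_{24}}a\,dV_Q,\qquad\tau_Q=\int_{K_{11}\cap\{|x|>1/32\}}a\,dV_Q+(\mu\ell)^{1/2}.$$

Put $r_k=\cE^{1/(2m)}$, and fix any sequence $\eta_k\to0$ with $\eta_k\ge r_k^{1/6}$. Select all cubes of generation one, finding $c_Q$ by a small translation from $0$. Call a selected cube $Q$ \emph{terminal} if
$$\sum_{Q'\supseteq Q}t_{Q'}^{1/2}>\eta_k.$$
If $Q$ is not terminal, select its children, finding their points by small translations from $c_Q$. This is possible as long as $V_Q$ is $\delta_0$-close in $K_{32}$, for a fixed $\delta_0\ll\delta_*$.

\begin{lemma}\label{persist}
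For large $k$ the construction never fails, and $V_Q\to\bC$ in $K_{32}$ uniformly over the selected cubes. If $Q'$ is a child of a non-terminal cube $Q$, then
\begin{equation}\label{rec}
\beta_Q\le\tfrac13\beta_{Q'}+C\tau_Q,\qquad|c_{Q'}-c_Q|^2\lesssim\ell(Q)^2(\beta_Q+\beta_{Q'}+\tau_Q).
\end{equation}
The second inequality also holds if $Q'$ is a selected cube of the same generation as $Q$ with $|y_{Q'}-y_Q|_\infty\le5\ell(Q)$.
\end{lemma}

\begin{proof}
Suppose that $V_Q$ is $\delta_0$-close and $Q'$ is a child. Since $V_Q$ is centered, Proposition~\ref{wing}, applied about the axis through $c_{Q'}$, gives the first inequality. For the second, integrate
$$|(c_{Q'}-c_Q)^\perp|^2\le2|(x-c_Q)^\perp|^2+2|(x-c_{Q'})^\perp|^2$$
against the weight which defines $\beta_{Q'}$. Use (\ref{nondeg}) on the left and Proposition~\ref{wing} on the right.

If the uniform convergence fails, there are $\delta'\in(0,\delta_0]$ and, along a subsequence, chains $Q_1\supset\dots\supset Q_{l+1}$ in which only the last $V_{Q_j}$ fails to be $\delta'$-close. A subsequential limit $W$ of $V_{Q_l}$ has $a=0$ in $K_{24}$. By Lemma~\ref{cyl}(b) it is a translated classical cone in $K_{20}$. As $V_{Q_l}$ is centered, $\beta_{Q_l}\to0$ and the axis of $W$ is $L_0$. The first inequality of (\ref{rec}) now gives
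$$\sum_{j\le l}(\beta_{Q_j}+\tau_{Q_j})^{1/2}\lesssim\beta_{Q_l}^{1/2}+\eta_k+\mu^{1/4}\to0.$$
By (\ref{drift}), Proposition~\ref{wing} and the second inequality, a multiple of this sum bounds $\|\omega(V_{Q_l},L_0)-\omega(V_{Q_1},L_0)\|$. Hence $W=\bC$ in $K_{20}$. So $V_{Q_{l+1}}\to\bC$ in $K_{32}$, a contradiction.

Finally, nearby cubes of one generation satisfy $|c_{Q'}-c_Q|=o(\ell)$ uniformly. Indeed, the same statement for their parents gives $|c_{Q'}-c_Q|\le\ell$, and both $V_Q$ and $V_{Q'}$ are close to $\bC$. The proof of the second inequality then applies again.
\end{proof}

Put $e(Q)=\ell^m(\beta_Q+\tau_Q)$ if $Q$ is not terminal, and $e(Q)=\ell^m$ if it is. Summing over the selected cubes of generation $j$, define
$$\be_j=\sum e(Q),\qquad\ba_j=\sum_{\rm non\mbox{-}terminal}\ell^m\tau_Q,\qquad\bs_j=\sum_{\rm terminal}\ell^m.$$
Then $\ba_j\lesssim\cE$ by bounded overlap, and trivially $\be_j\lesssim\ell_j$. Averaging (\ref{rec}) over the $2^{m-1}$ children $Q'$ of $Q$ gives
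\begin{equation}\label{rec2}
\ell(Q)^m\beta_Q\le\tfrac23\sum_{Q'}\ell(Q')^m\beta_{Q'}+C\ell(Q)^m\tau_Q.
\end{equation}
Let $c_j(y)=c_Q$, where $Q\ni y$ is the smallest selected cube of generation at most $j$. It follows that
\begin{equation}\label{sums}
\be_j\lesssim\sum_{l\ge j}\big(\tfrac23\big)^{l-j}(\ba_l+\bs_l),\qquad\int_Y|c_{j+1}-c_j|^2\lesssim\ell_j(\be_j+\be_{j+1}).
\end{equation}

\noindent{\bf Covering property.} Fix $j$ and let $k$ be large. Then $\|V\|$-almost every $(x,y)$ with $|x|<\ell_j$ and $y\in Y$ belongs to
$$\{|x-c_Q|<2\ell\}\ \mbox{ with $Q$ terminal},\quad\mbox{or}\quad\{\ell/2\le|x-c_Q|<2\ell\}\ \mbox{ with $Q$ non-terminal},$$
for some $Q\ni y$ of generation at least $j$. To see this, take the last $Q\ni y$ with $|x-c_Q|<2\ell$. The points for which there is no last one form a null set, since these boxes have total mass $O(\ell_l)$ in generation $l$.

\begin{lemma}\label{carl}
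For large $k$, terminal cubes have side at most $r_k$. For any cube $Y'\subset Y$,
$$\sum_{{\rm terminal}\ Q\subset Y'}\ell^m\lesssim\eta_k^{-3}\int_{{\mathcal T}_k}a^{3/2}\,dV.$$
Here ${\mathcal T}_k$ is a neighborhood of $\{0\}\times Y'$ whose radius tends to zero and does not depend on $\eta_k$.
\end{lemma}

\begin{proof}
Since $t_Q\le\ell^{-m}\cE$, the cubes with $\ell>r_k$ contribute $O(\cE^{1/4})=o(\eta_k)$ to the sum in the definition of a terminal cube. So they are not terminal, and their points $c_Q\to0$ do not depend on $\eta_k$. Consider from now on only selected cubes with $\ell\le r_k$ which meet $Y'$. Their boxes $K_{24\ell}(Z_Q)$ lie in a neighborhood ${\mathcal T}_k$ as stated.

By H\"older's inequality, a terminal cube $Q$ satisfies
$$\eta_k^3\lesssim\sum_{Q'\supseteq Q}\big(\ell(Q')/\ell(Q)\big)^{1/2}t_{Q'}^{3/2}.$$
Multiply by $\ell(Q)^m$ and sum over the terminal cubes, which are disjoint. The right side is then at most $\sum_{Q'}\ell(Q')^mt_{Q'}^{3/2}$.

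The sets $\{y\in Q',\ \frac32\ell\le|x-c_{Q'}|\le2\ell\}$ are disjoint, and each has mass comparable to $\ell^m$. On each, the centered maximal function of $a1_{{\mathcal T}_k}$ with respect to $\|V\|$ is at least a fixed multiple of $t_{Q'}$. The maximal inequality in $L^{3/2}(\|V\|)$ completes the proof.
\end{proof}

\section{Regularity of blow-ups}\label{blowups}

We shall blow up both at unit scale and inside small selected cubes, so we state the hypotheses in a form which covers both. Let $\gamma\in(0,1/2)$ be a small constant, to be fixed in Step 5 below.

\noindent{\bf Hypotheses (H).} $V_k\to\bC$ in $K_{15}$. Each $V_k$ carries selected cubes in $Y$ satisfying the conclusions of Lemma~\ref{persist}, and each fixed generation has no terminal cubes for large $k$. There are $h=h_k\to0$ and a constant $C_0$ such that:
\begin{itemize}
\item[(H1)] $|c_1|\le C_0h$, and $\limsup_kh^{-2}\be_j\le C_02^{\gamma j}$ for each $j$;
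\item[(H2)] $\lim_{r\to0}\limsup_k\,h^{-1}\int_{\{|x|<r,\,y\in Y\}}a^{1/2}\,dV_k=0$.
\end{itemize}

Let $\cU=(0,2)\times{\rm int}\,Y$. By (H1), $\mu\lesssim h^4$. By (H1), (\ref{rec}), Proposition~\ref{wing} and Lemma~\ref{const}, each wing has $\sigma\lesssim h^2$ on compact subsets of $\cU$. Along a subsequence we therefore have weak limits on $\cU$:
$$h^{-2}M^i_k\to M^i,\qquad h^{-2}T_k^i\to T^i,\qquad h^{-1}\Pi_\#\big(e_\alpha^\perp\|V_k^i\|\big)\to q_i\zeta^i_\alpha\cL .$$
Here $\zeta_\alpha^i\in L^2_{\rm loc}$. Its values lie in $\R^d$ and are orthogonal to $w_i$, because $e_\alpha^\perp\cdot e_{\alpha'}=g_{\alpha\alpha'}$. Define
$$T^\circ_{\alpha\alpha'}=\sum_i\big(T^i_{\alpha\alpha'}-q_i\,\zeta_\alpha^i\cdot\zeta^i_{\alpha'}\,\cL\big),\qquad M^\circ=\sum_i\big(M^i-\tfrac12q_i|\zeta^i|^2\cL\big).$$
Lower semicontinuity gives $T^\circ\ge0$. If $c$ is an affine function of $y$ with values in $\R^d$, then expanding the squares gives, on $\cU$,
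\begin{equation}\label{shift}
\begin{split}
h^{-2}\Pi_\#\big(|(x-hc)^\perp|^2\|V_k\|\big)&\to s^2T^\circ_{00}+\sum_iq_i|s\zeta_0^i-c^{\perp_i}|^2\cL,\\
h^{-2}\Pi_\#\big(|(e_p+hc)^\perp|^2\|V_k\|\big)&\to T^\circ_{pp}+\sum_iq_i|\zeta_p^i+c^{\perp_i}|^2\cL.
\end{split}
\end{equation}

\begin{theorem}\label{reg}
Assume {\rm(H)}. There are a smooth map $\kappa:{\rm int}\,Y\to\R^d$ and harmonic maps $u^i:\cU\to\R^d$, smooth up to $s=0$, such that
$$\zeta^i_p=-\partial_pu^i,\qquad s\zeta^i_0=u^i-s\partial_su^i,\qquad u^i(0,\cdot)=\kappa^{\perp_i}.$$
For $Y'\Subset{\rm int}\,Y$ and $\cU'=(0,\frac12)\times Y'$,
$$\sup_{\cU'}|\partial_pu^i|+\int_{\cU'}s^{-1}\,d\tr T^\circ\le C(Y',C_0).$$
\end{theorem}

\begin{proof}
{\sc Step 1:} \emph{$M^\circ\ge0$.} Fix a wing and $0\le\varphi\in C_c^\infty(\cU)$. By Lemma~\ref{const}, the set $G_k=\{\sN_k<q_i\}\cap\spt\varphi$ has measure $O(h^2)$. Lemma~\ref{pot} and mollification give smooth convex functions $\Phi_k$ with
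$$0\le\Delta\Phi_k\le1,\qquad\int_{G_k}(1-\Delta\Phi_k)=o(h^2),\qquad{\rm Lip}\,\Phi_k\to0.$$
Use $\xi=\varphi\nabla\Phi_k$ in (\ref{F}). Since $D^2\Phi_k:T\ge0$, this gives $\int\varphi\Delta\Phi_k\,dM_k^i\ge-o(h^2)$. Also $\int\varphi(1-\Delta\Phi_k)(\sN_k-q_i)\ge-o(h^2)$. Adding these and using (\ref{jac}), we get
$$\int\varphi\,dM^i_k\ge\int\varphi(1-\Delta\Phi_k)(1-J)\,dV^i_k-o(h^2)\ge\tfrac12\int\varphi\,\lambda_k\tr g\,dV_k^i-o(h^2).$$
Here $\lambda_k=(1-\Delta\Phi_k)\cdot2(1-e^{-\tr g/2})/\tr g$ takes values in $[0,1]$. It tends to $1$ in measure, because $\int\varphi\Delta\Phi_k\to0$ and $\sigma\to0$. Inserting the factor $\lambda_k^{1/2}$ therefore does not change the weak limit of $e_\alpha^\perp/h$. Lower semicontinuity gives $M^i\ge\frac12q_i|\zeta^i|^2\cL$.

\noindent{\sc Step 2:} \emph{the harmonic maps.} Apply (\ref{ang}) to a wing, with $f$ linear. We find
$$h^{-1}\int w\,\partial_\alpha\varphi\,dV_k^i\to q_i\int\varphi\,\zeta^i_\alpha/s.$$
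Hence there is $v^i\in W^{1,2}_{\rm loc}(\cU;\R^d)$ with $\partial_\alpha v^i=-\zeta_\alpha^i/s$, and this limit equals $q_i\int v^i\partial_\alpha\varphi$. Put $u^i=sv^i$. The formulas for $\zeta^i$ follow. Testing ($\cS1$) with $\varphi$ times a constant vector of $\R^d$ gives
\begin{equation}\label{transl}
\int\Big(\partial_s\varphi\;w-\sum_\alpha\partial_\alpha\varphi\,(e_\alpha^\perp)_{\R^d}\Big)\,dV_k=O(\mu),
\end{equation}
and the same holds for each wing. Divide by $h$ and pass to the limit. This gives $\int\nabla\varphi\cdot\nabla u^i=0$.

\noindent{\sc Step 3:} \emph{traces.} Along a subsequence, $c_j/h\to\kappa_j$ for each $j$. By (\ref{sums}), $\kappa_j\to\kappa$ in $L^2(Y)$, with $\|\kappa_j-\kappa\|^2\lesssim\ell_j^{1-\gamma}$. For each $Q$ of generation $j$, Proposition~\ref{wing} and (\ref{shift}) give
\begin{equation}\label{loc}
\int_{[\ell_j,2\ell_j]\times Q}\Big(s^2\,dT^\circ_{00}+\sum_i|s\zeta_0^i-\kappa_j^{\perp_i}|^2\,d\cL\Big)\lesssim\ell_j^2\limsup_kh^{-2}e(Q).
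\end{equation}
So the integral of $|s\zeta^i_0-\kappa^{\perp_i}|^2$ over $[\ell_j,2\ell_j]\times Y$ is $O(\ell_j^{2-\gamma})$. Now
$$u^i(s,\cdot)-\kappa^{\perp_i}=s\big(u^i(1,\cdot)-\kappa^{\perp_i}\big)+s\int_s^1\big(r\zeta_0^i(r,\cdot)-\kappa^{\perp_i}\big)\frac{dr}{r^2}.$$
This is $O(s^{(1-\gamma)/2})$ in $L^2_{\rm loc}({\rm int}\,Y)$.

\noindent{\sc Step 4:} \emph{smoothness at the axis.} We use the reflection argument of \cite{S2} and \cite[Section 12]{W}. Let $\phi\in C_c^\infty([0,2)\times{\rm int}\,Y)$ be independent of $s$ near $s=0$. Then (\ref{transl}) holds for $\varphi=\partial_p\phi$, and $\partial_s\varphi=\partial_p(\partial_s\phi)$ is a derivative of a function compactly supported in $\cU$. By (H2) we may pass to the limit as in Step 2. With $U=\sum q_iu^i$, integration by parts then gives
$$\int_\cU\partial_pU\,\Delta\phi=0.$$
By (H1), $\partial_pu^i$ is bounded in $L^1(\cU)$ in terms of $C_0$. By approximation the identity extends to all smooth $\phi$ which are even in $s$. So the even extension of $\partial_pU$ is harmonic.

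By Step 3 its trace is $\sum q_i(\partial_p\kappa)^{\perp_i}$. Thus $\kappa$ is smooth, by (\ref{nondeg}). Each $u^i$ is now harmonic with smooth boundary values, and hence smooth up to $s=0$. The estimates for harmonic functions bound $\partial_pu^i$ as asserted.

\noindent{\sc Step 5:} \emph{the estimate for $T^\circ$.} Pass to the limit in (\ref{F}) with $\xi=(\varphi,0)$. Since $\dv(s^2\nabla v^i)=0$, the pair $(\frac12|\zeta^i|^2,\ \zeta^i_\alpha\cdot\zeta^i_{\alpha'})$ satisfies the same identity as $(M^i,T^i)$. Subtracting, we have
$$\int\partial_s\varphi\,dM^\circ-\sum_\alpha\int\partial_\alpha\varphi\,dT^\circ_{0\alpha}+\int\frac\varphi s\,d\tr T^\circ=0.$$
Take $\varphi=\chi(y)^2\vartheta_j(s)\psi(s)$, multiplied by a fixed cutoff in $s\in[\frac12,1]$. Here $\chi\in C_c^\infty({\rm int}\,Y;[0,1])$, the function $\vartheta_j$ increases from $0$ to $1$ on $[\ell_j,2\ell_j]$, and $\psi\ge0$ is increasing. Put $a^\circ=\sum_pT^\circ_{pp}$. By Step 1 we may discard $M^\circ$ on $\{s<\frac12\}$. Integrating over this set, we obtain
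\begin{equation}\label{poh}
\begin{split}
&\int\chi^2\vartheta_j\Big[\Big(\frac\psi s-\psi'\Big)dT^\circ_{00}+\frac\psi s\,da^\circ\Big]\\
&\qquad\le C+\int\chi^2\psi\vartheta_j'\,dT_{00}^\circ+2\sum_p\int\vartheta_j\psi\,\chi\,\partial_p\chi\,dT^\circ_{0p}.
\end{split}
\end{equation}

Let $S_j=\int_{\{\ell_j\le s<1/2\}}\chi^2da^\circ$, so that $S_j=O(2^{\gamma j})$. Iterate (\ref{rec2}) with the weights $\chi(y_Q)^2$, and use (\ref{loc}), (H1) and the bound for $\partial_pu^i$. For $j\ge6$ this gives
\begin{equation}\label{ba}
\int_{\{\ell_j\le s\le2\ell_j\}}\chi^2dT_{00}^\circ\le C_1\sum_{l\ge j-4}\big(\tfrac23\big)^{l-j}(S_l-S_{l-1})+C\ell_j^{1-\gamma},
\end{equation}
where $C_1$ is independent of $\gamma$, $\chi$ and $C_0$.

First take $\psi=s$. The last term of (\ref{poh}) is then bounded, because $\tr T^\circ$ has mass $O(2^{\gamma l})$ on $\{\ell_l\le s\le2\ell_l\}$. Using (\ref{ba}), shifting $j$ and summing by parts, we get
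$$S_j\le C_2+C_3\sum_{l>j}\big(\tfrac23\big)^{l-j}(S_l-S_j).$$
The constant $C_3$ is again independent of $\gamma$, $\chi$ and $C_0$. Fix $\gamma$ so that $C_3\sum_{l\ge1}(\frac23)^l(2^{2\gamma l}-1)\le\frac12$. Given $j_1$, choose $j\ge j_1$ which maximizes $2^{-2\gamma j}S_j$. Then $S_{j_1}\le S_j\le2C_2$. Thus $\int\chi^2da^\circ\le2C_2$, and the right side of (\ref{ba}) tends to zero as $j\to\infty$. This holds for every $\chi$.

Now take $\psi=s(s^2+\rho^2)^{-1/2}$ with $0<\rho<1$, so that $\psi/s-\psi'=\psi^3/s$. Since $T^\circ\ge0$, the last term of (\ref{poh}) is at most
$$\frac12\int\chi^2\vartheta_j\frac{\psi^3}s\,dT^\circ_{00}+2\int\frac s\psi|\nabla\chi|^2\,da^\circ .$$
The first integral is absorbed on the left. The second is bounded, because $s/\psi\le2$. Let $j\to\infty$ and then $\rho\to0$. This gives the required bound.
\end{proof}

\section{A stability inequality along the axis}\label{stab}

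This section contains our only use of the inequality ($\cS2$), and of the assumption $m\le4$.

\begin{theorem}\label{stability}
Let $V$ satisfy {\rm($\cS1$)} and {\rm($\cS2$)} in $K_2$, with $\mu\le1$. For each $\eps>0$,
$$\int_{K_1}a^2\,dV\le\eps\int_{K_2}a\,dV+C_\eps\int_{K_2}\big(a1_{\{|x|\ge1\}}+|x^\perp|^2+\mu\big)\,dV.$$
\end{theorem}

\begin{proof}
Put $l=m-1$. Let $\chi(y)$ and $\varrho(s)$ be cutoffs which equal one on $\{|y|_\infty\le1\}$ and on $[0,1]$, with $\varrho\chi$ supported in $K_2$. For a unit vector $\theta\in\R^l$, a large number $\lambda$ and a phase $\phi\in\{0,\pi/2\}$, define
$$f=\lambda^{-1}\chi\sin(\lambda\theta\cdot y+\phi)\,\theta,\qquad\psi=l^{-1}\chi\cos(\lambda\theta\cdot y+\phi),$$
$$\xi=\varrho\,(\psi s,\,f),\qquad\upsilon=\xi\dv\xi-(\xi\cdot\nabla)\xi .$$
For $|x|\le1$ the lifts are $\hat\xi=\psi x+f$ and $\hat\upsilon=l^{-1}\chi^2x+\psi f$, so both are smooth. Put
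$$I(X,S)=\sB_S(D\hat\xi)-\dv_S\hat\upsilon.$$
By ($\cS1$) and ($\cS2$), $\int I\,dV\ge-C_\lambda\mu\|V\|(K_2)$.

Suppose first that $|x|\ge1$, and let $S_0={\rm span}\{e_0,\dots,e_l\}$. Then $I(X,S_0)=(\dv\xi)^2-\tr((D\xi)^2)-\dv\upsilon=0$. Both $D\hat\xi$ and $D\hat\upsilon$ commute with reflection in $S_0$, so $S_0$ is a critical point of $I(X,\cdot)$. Hence $|I|\le C_\lambda(a+b)\le C_\lambda(a+|x^\perp|^2)$.

Suppose now that $|x|\le1$. Let $\pi_x$ and $\pi_y$ be the coordinate projections. Then
$$D\hat\xi=\psi\,{\rm Id}+(Df-\psi\pi_y)+x\otimes\nabla\psi.$$
We have $|\pi^\perp\pi_y|=a^{1/2}$ and $|\pi_y\pi x|=|\pi_yx^\perp|\le a^{1/2}|x^\perp|$. So the term $x\otimes\nabla\psi$ changes $\sB_S$ by at most $C_\lambda(a^{1/2}|x^\perp|+|x^\perp|^2)$. Also $0\le\sB_S(\theta\otimes\nabla\chi)\lesssim a$. Averaging over the two phases removes the products of sine and cosine. The average of $I$ is therefore
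$$\tfrac12\chi^2E_\theta+O(\lambda^{-2}a)+O\big(C_\lambda(a^{1/2}|x^\perp|+|x^\perp|^2)\big),$$
where $E_\theta=\sB_S(\theta\otimes\theta+l^{-1}\pi_x)-2(1+a)/l$.

It remains to average $E_\theta$ over the unit sphere. Write $\theta\otimes\theta+l^{-1}\pi_x=l^{-1}{\rm Id}+H$, where $H=\theta\otimes\theta-l^{-1}\pi_y$. This matrix has trace zero and mean zero, so the cross term in $\sB_S$ has mean zero. Let $G=(g_{pp'})$, whose trace is $a$. Then $\sB_S(l^{-1}{\rm Id})=(l+1)/l$, and
$$\sB_S(H)=-|H|^2+3\tr(GH^2)+(\tr GH)^2-2\tr(GHGH).$$
Here $|H|^2=(l-1)/l$, and the mean of $H^2$ is $(l-1)l^{-2}\pi_y$. The means of $(\tr GH)^2$ and $\tr(GHGH)$ are, respectively,
$$\frac{a^2+2|G|^2}{l(l+2)}-\frac{a^2}{l^2}\qquad\mbox{and}\qquad\frac{a^2+2|G|^2}{l(l+2)}-\frac{|G|^2}{l^2}.$$
Consequently the mean of $E_\theta$ equals
\begin{equation}\label{Ebar}
\frac{m-4}{(m-1)^2}\,a-\frac{2m\,a^2-4|G|^2}{(m-1)^2(m+1)}.
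\end{equation}
Since $|G|^2\le a^2$ and $a\le m-1$, this is at most $-\frac4{45}a^2$ for $m=2,3,4$. Choose $\lambda$ large and apply Young's inequality to $a^{1/2}|x^\perp|$.
\end{proof}

\section{Non-concentration of the excess}\label{nonconc}

We return to a sequence $V_k$ as in Section~\ref{tree}, and show that none of its excess is lost on the axis in the blow-up.

\begin{theorem}\label{noconc}
Hypotheses {\rm(H)} hold with $h=\cE^{1/2}$. Along a subsequence,
$$\lim_{r\to0}\ \limsup_k\ \cE^{-1}\int_{\{|x|<r,\ |y|_\infty<1\}}\big(a+|x^\perp|^2\big)\,dV_k=0.$$
\end{theorem}

\begin{proof}
{\sc Step 1:} \emph{Hypotheses {\rm(H)} and the term $|x^\perp|^2$.} Select cubes with $\eta_k=r_k^{1/6}$. By Lemma~\ref{carl}, $\bs_j\lesssim\ell_j^{-1/2}\cE$, and $\bs_j=0$ for fixed $j$ and large $k$. Since $\frac23\sqrt2<1$, (\ref{sums}) gives
$$\be_j\lesssim\ell_j^{-1/2}\cE,\qquad\limsup_k\cE^{-1}\be_j\lesssim1.$$
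A cube of generation one has $\beta_Q\lesssim\cE$, because $V_Q$ is centered. As in (\ref{rec}), this gives $|c_1|^2\lesssim\cE$. So (H1) holds, and $\int_Y|c_j|^2\lesssim\cE$ uniformly in $j$. The set $\{|x|<r,\ y\in Y\}$ has mass $O(r)$, so (H2) follows from the Cauchy--Schwarz inequality. By the covering property and Proposition~\ref{wing}, for fixed $j$ and large $k$,
\begin{equation}\label{xperp}
\int_{\{|x|<\ell_j,\ y\in Y\}}|x^\perp|^2dV_k\lesssim\sum_{l\ge j}\Big(\ell_l^2\,\be_l+\ell_l\int_Y|c_l|^2\Big)\lesssim\ell_j\,\cE .
\end{equation}

\noindent{\sc Step 2:} \emph{the integral of $a^2$.} Pass to a subsequence for which Theorem~\ref{reg} holds, and let $Y'\Subset{\rm int}\,Y$. Apply Theorem~\ref{stability} to $V_{Z,r}$, where $Z=(h\kappa(y_0),y_0)$ and $y_0$ ranges over the points near $Y'$ of a grid of spacing $r$. Sum the resulting inequalities. Theorem~\ref{reg}, (\ref{shift}) and (\ref{xperp}) give
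$$\limsup_k\cE^{-1}\int_{\{|x|<r/2,\ y\in Y'\}}a^2\,dV_k\le C\eps+C_\eps r.$$
Hence $\int_{{\mathcal T}_k}a^2\,dV_k=o(\cE)$ for the neighborhoods ${\mathcal T}_k$ of Lemma~\ref{carl}. By the Cauchy--Schwarz inequality, $\int_{{\mathcal T}_k}a^{3/2}\,dV_k=o(\cE)$ as well.

From now on take $Y'=[-\frac74,\frac74)^{m-1}$, and let $\be_j,\ba_j,\bs_j$ denote sums over cubes in $Y'$, for $j\ge6$. Select cubes afresh, with $\eta_k\to0$ so slowly that Lemma~\ref{carl} gives
\begin{equation}\label{few}
\sum_j\bs_j=o(\cE).
\end{equation}
By (\ref{rec2}) we then have $\be_j\lesssim\cE$ uniformly in $j$.

\noindent{\sc Step 3:} \emph{decay at intermediate scales.} For a selected cube $Q$ of generation $j$, let $Y(Q)$ be the cube of side $8\ell_j$ centered at the lowest corner of $Q$. Summing over the selected cubes $Q'\subset Y(Q)$ of generation at least $j$, put
$$W(Q)=\sum_{Q'}\big(\ell(Q')/\ell_j\big)^\gamma e(Q').$$
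Say that $Q$ has \emph{depth $\nu$} if all dyadic cubes in $Y(Q)$ of generations $j,\dots,j+\nu$ are selected and non-terminal.

We claim that for each $\theta>0$ there are integers $\nu\ge j_*\ge1$ such that, for large $k$, every cube $Q$ of depth $\nu$ satisfies
\begin{equation}\label{local}
\sum_{Q'\subset Q\ {\rm of\ generation}\ j+j_*}\ell(Q')^m\tau_{Q'}\le\theta\,W(Q).
\end{equation}
To see this, consider any sequence of cubes $Q$ for which $k$ and the depth tend to infinity. Translate $c_Q$ to the origin and rescale so that $Y(Q)$ becomes $Y$. Put $h^2=(2\ell_j)^{-m}W(Q)$. By Lemma~\ref{persist}, $h\to0$ and (H1) holds with a fixed $C_0$.

The covering property and the Cauchy--Schwarz inequality bound the integral in (H2) by a multiple of
$$\sum_{\ell(Q')\lesssim r}\ell(Q')^{m/2}e(Q')^{1/2}\lesssim h\Big(\sum_{\ell(Q')\lesssim r}\ell(Q')^{m-\gamma}\Big)^{1/2}\lesssim h\,r^{(1-\gamma)/2}.$$
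So Theorem~\ref{reg} applies. It shows that, for fixed $j_*$, the upper limit of the left side of (\ref{local}) divided by $W(Q)$ is at most $C2^{-j_*}$, with $C$ independent of the sequence. Choosing $j_*$ with $C2^{-j_*}<\theta$ proves the claim.

\noindent{\sc Step 4:} \emph{summation.} Let $\chi$ be a Lipschitz cutoff, equal to one on $\{|y|_\infty\le1\}$ and supported in $\{|y|_\infty\le\frac32\}$. Let $\be_j^\chi$ and $\ba_j^\chi$ be the sums $\be_j$ and $\ba_j$ with the weights $\chi(y_Q)$.

Suppose that a selected cube $Q$ of generation $j\ge6$, with $\chi(y_Q)\ne0$, does not have depth $\nu$. Then $Y(Q)$ meets a terminal cube of some generation $l\le j+\nu$. A given terminal cube arises in this way for $O(1)$ cubes of each generation $j\le l$. If $j>l$, then $Q$ lies outside it and near its boundary, so it arises for $O(2^{(j-l)(m-2)})$ cubes. By (\ref{few}), the sum of $\ell^m$ over all such $Q$ is $o(\cE)$. For these cubes the left side of (\ref{local}) is $O(\ell^m)$.

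Now sum (\ref{local}) with the weights $\chi(y_Q)$ over all generations $j\ge j_0$, and do the same with (\ref{rec2}). The variation of $\chi$ causes an error $O(\ell_j\cE)$ in generation $j$. We obtain
\begin{align*}
\sum_{j\ge j_0+j_*}\ba_j^\chi&\le C\theta\sum_{j\ge j_0}\be_j^\chi+C\ell_{j_0}\cE+o(\cE),\\
\sum_{j\ge j_0}\be_j^\chi&\le C\sum_{j\ge j_0}\ba_j^\chi+C\ell_{j_0}\cE+o(\cE),
\end{align*}
with $C$ independent of $\theta$. All these sums are finite. Fixing $\theta$ small, we conclude that
$$\sum_{j\ge j_0}\be^\chi_j\lesssim\sum_{j_0\le j<j_0+j_*}\ba_j^\chi+\ell_{j_0}\cE+o(\cE).$$
By Theorem~\ref{reg} at unit scale, $\limsup_k\cE^{-1}\ba_j^\chi\lesssim\ell_j$ for each fixed $j$. By the covering property, a multiple of the left side bounds the integral of $a$ over $\{|x|<\ell_{j_0},\ |y|_\infty<1\}$. Let $k\to\infty$ and then $j_0\to\infty$. Together with (\ref{xperp}), this proves the theorem.
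\end{proof}

\section{Excess decay and the Minimum Distance Theorem}\label{MD}

By monotonicity there is $\Lambda$ such that $\|V_{Z,r}\|(K_{24})\le\Lambda$ whenever $V$ is $1$-close in $K_{32}$, $Z\in K_1$ and $r\le1$. Call a pair $(V,L)$ \emph{$\delta$-admissible} if $V\in\cS(K_{24},\mu)$, $\|V\|(K_{24})\le\Lambda$, and
$$\cE(V,L)+\dist(L,L_0)+\|\omega(V,L)-\omega_\bC\|\le\delta .$$
A stationary integral varifold with $a_L=0$ and $x_L^\perp=0$ is a classical cone with axis $L$. So $\delta$-admissible varifolds converge to $\bC$ in $K_{24}$ as $\delta\to0$.

\begin{lemma}\label{decay}
There is $\delta_1>0$ with the following property. If $(V,L)$ is $\delta_1$-admissible, then there is a dyadic number $\ell\in[\delta_1,2^{-10}]$ such that each dyadic cube $Q\subset[-\frac12,\frac12)^{m-1}$ of side $\ell$ has a point $P_Q\in\R^d\times\{y_Q\}$ and a subspace $L_Q$ satisfying
$$\dist(P_Q,L)+\dist(L_Q,L)\le\delta_1^{-1}\cE(V,L)^{1/2},$$
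$$\sum_Q|Q|\,\cE(V_{P_Q,\ell},L_Q)\le\tfrac14\cE(V,L).$$
\end{lemma}

\begin{proof}
Otherwise take a counterexample for each $\delta_1=1/k$. After rotations which tend to the identity, we may assume $L=L_0$. These rotations move the boxes below by $o(1)$, and we allow for this by using slightly larger boxes. Apply Theorems~\ref{noconc} and~\ref{reg} with $h=\cE^{1/2}$. For a fixed $\ell$, let $P_Q+L_Q$ be the graph of the affine map
$$y\mapsto h\kappa_Q(y),\qquad\kappa_Q(y)=\kappa(y_Q)+D\kappa(y_Q)(y-y_Q).$$
Then $L_Q$ has an orthonormal basis $e_p+h\partial_p\kappa_Q+O(h^2)$. The position vector measured from $P_Q+L_Q$ has normal part $(x-h\kappa_Q)^\perp+O(ha^{1/2}+h^2)$. On $K_{25\ell}((0,y_Q))$, Theorem~\ref{reg} gives
$$\zeta_p^i+(\partial_p\kappa_Q)^{\perp_i}=O(\ell),\qquad s\zeta_0^i-\kappa_Q^{\perp_i}=O(\ell^2).$$
By Theorem~\ref{noconc} the axis contributes nothing in the limit. So (\ref{shift}) yields
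$$\limsup_k\cE^{-1}\sum_Q|Q|\,\cE(V_{P_Q,\ell},L_Q)\lesssim\int_{\{s\le25\ell,\ |y|_\infty\le1\}}\frac{d\tr T^\circ}s+\ell^2+\ell^{1/2}.$$
The right side tends to zero with $\ell$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mindist}]
Decrease $\delta_1$ so that no even measure lies within $\delta_1$ of $\omega_\bC$. In the situation of Lemma~\ref{decay}, (\ref{drift}) and the first inequality of the lemma give
$$\|\omega(V_{P_Q,\ell},L_Q)-\omega(V,L)\|\le C(\delta_1)\,\cE(V,L)^{1/2}.$$
Let $\delta\ll\delta_1$. Since $\bC\in\cZ$, there is a $1$-close varifold $V$ in $K_{32}$ such that $(V,L_0)$ is $\delta$-admissible.

We apply Lemma~\ref{decay} repeatedly, beginning at stage zero with the cube $[-\frac12,\frac12)^{m-1}$. A cube $Q$ of stage $j$ comes with $P_Q$, $L_Q$ and $\cE_Q=\cE(V_{P_Q,\ell(Q)},L_Q)$. Discard $Q$ if $\cE_Q>2^{-j}\delta^{1/2}$, and otherwise subdivide it by the lemma. Along a chain of retained cubes, the total change of $L_Q$ and of $\omega$ is at most $C(\delta_1)\delta^{1/4}$, and the points $P_Q$ stay in $K_1$. So all retained pairs are $\delta_1$-admissible, and the process continues.

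At stage $j$ we have $\sum|Q|\cE_Q\le4^{-j}\delta$. The cubes discarded at that stage therefore have total measure at most $2^{-j}\delta^{1/2}$. Hence the points $y$ which are never discarded form a set of positive measure.

For such a point $y$, with chain $Q_j$, the points $P_{Q_j}$ converge to some $Z\in\R^d\times\{y\}$. Moreover $|Z-P_{Q_j}|\lesssim\ell(Q_j)$, and the distance from $Z$ to $P_{Q_j}+L_{Q_j}$ is $o(\ell(Q_j))$. Since $\cE_{Q_j}\to0$, a subsequence of $V_{Z,\ell(Q_j)}$ converges to a classical cone. Its measure $\omega$ lies within $\delta_1$ of $\omega_\bC$, so it is a junction. Thus the projection of $\jun V$ to $\R^{m-1}$ has positive measure, contrary to ($\cS3$).
\end{proof}

\section{Riemannian manifolds and the Min-Max Theorem}\label{mm}

Embed the closed manifold $N$ isometrically in some $\R^n$. A varifold in $N$ is stationary and stable in an open set if its mass has zero first derivative and nonnegative second derivative along the flow of each vector field of $N$ supported there.

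\begin{lemma}\label{riem}
Such a varifold satisfies {\rm($\cS1$)} and {\rm($\cS2$)} with $\mu$ depending only on the embedding.
\end{lemma}

\begin{proof}
Condition ($\cS1$) is standard. For a field $\Psi$ tangent to $N$, the second derivative of mass is
$$\int\big(\sB_S(D\Psi)+\dv_S(D\Psi\,\Psi)\big)\,dV.$$
The tangential part of $D\Psi\,\Psi$ contributes zero, and its normal part contributes $O(\int|\Psi|^2dV)$. For general $\Psi$, let $P$ be the projection onto $TN$. Since $S\subset TN$,
$$\sB_S(D\Psi)\ge\sB_S(P\,D\Psi)=\sB_S(D(P\Psi))+O\big(|\Psi||D\Psi|+|\Psi|^2\big).$$
This gives ($\cS2$).
\end{proof}

We recall the definition from \cite[3.1]{P}, with coefficients in ${\mathbf Z}$ or ${\mathbf Z}_2$. Let $R$ be a rectifiable $m$-chain with no boundary in an open set $U\subset N$. A \emph{$\delta$-deformation} of $R$ in a set $K\subset U$ is a finite sequence $R=R_0,\dots,R_l$ such that each $R_i-R$ is a cycle supported in $K$, consecutive terms are within $\delta$ in the flat norm, and ${\mathbf M}(R_i)\le{\mathbf M}(R)+\delta$.

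A varifold $V$ is \emph{almost minimizing in $U$} if there are $\eps_k\to0$, $\delta_k>0$ and chains $R_k$ with $|R_k|\to V$ in $U$, such that no $\delta_k$-deformation in $U$ lowers the mass of $R_k$ by more than $\eps_k$. Such a varifold is stationary in $U$ (\cite[3.3]{P}). It is \emph{almost minimizing in small annuli} if each point has a radius $r>0$ such that this holds in every annulus about the point with outer radius at most $r$. The varifolds produced by the Almgren--Pitts method are stationary, integral, and almost minimizing in small annuli (\cite[3.13 and 4.10]{P}).

\begin{proof}[Proof of Theorem~\ref{minmax}]
Let $W=\lim V_{Z,r_j}$ be a tangent cone. We first show that $W$ belongs to $\cZ$ in $\{1<|X|<3\}$, using the replacements of \cite[3.10--3.11]{P}.

Fix a large $j$. Let $K=N\cap\{r_j\le|X-Z|\le3r_j\}$, and let $U\supset K$ be an annulus in which $V$ is almost minimizing. Let $R_k^*$ have least mass among the final terms of $\delta_k$-deformations of $R_k$ in $K$. It exists by compactness, since a flat limit of final terms can be reached in one more step.

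A competitor of smaller mass can also be reached in one step if it differs from $R_k^*$ only in a sufficiently small ball in $K$, or if it is the image of $R_k^*$ under a short flow supported in $K$. So $R_k^*$ is locally area minimizing, stationary and stable in the interior of $K$. A classical cone which minimizes area over ${\mathbf Z}$ or ${\mathbf Z}_2$ is a plane, because its cross-section is a one-dimensional minimizing cone. By Lemma~\ref{riem}, $|R_k^*|$ therefore satisfies ($\cS1$)--($\cS3$) in the interior of $K$, with $\mu=\mu(N)$.

Let $V^{(j)}$ equal a subsequential limit of $|R_k^*|$ in $U$, and equal $V$ outside $K$. It is almost minimizing in $U$, and hence stationary in $N$. A subsequence of $(V^{(j)})_{Z,r_j}$ converges to a stationary varifold $W^*$ which agrees with $W$ outside $\{1\le|X|\le3\}$. The mass ratios of $W^*$ about the origin have the same limit at zero and at infinity. By the monotonicity formula $\|W^*\|$ is homogeneous, so $\|W^*\|=\|W\|$. In the open annulus $W^*$ belongs to $\cZ$, by a diagonal argument. It is therefore integral there, and equal to $W$.

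By homogeneity, every tangent cone of $W$ at a nonzero point belongs to $\cZ$. By Theorem~\ref{mindist}, none of them is a junction. If $W$ were a junction, it would be its own tangent cone at a nonzero point of its axis, since $m\ge2$. Hence $\jun V=\emptyset$.

Suppose next that $W=W'\times\R^{m-2}$. By \cite{AA}, the link of $W'$ is a finite geodesic net in a sphere. We have just seen that its tangent cone at each vertex is a sum of lines. So each edge continues through each vertex with the same multiplicity, and the link is a sum of great circles. Thus $W$ is a sum of planes. The last assertion of the theorem is Almgren's stratification (\cite[2.26--2.28]{A2}): the points at which no tangent cone is invariant along an $(m-2)$-dimensional subspace form a set of dimension at most $m-3$.
\end{proof}

\end{document}
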